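\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bu}{\mathbf u}
\newcommand{\ov}{\overline}

\begin{document}

\title{On the collision of point vortices with the free surface of gravity-capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{water waves, point vortices, finite time singularity, curvature blow-up}
\subjclass[2020]{35Q31, 35B44, 76B45, 76B47}

\begin{abstract}
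We prove that point vortices can hit the free surface of a two-dimensional deep gravity-capillary water wave in finite time. The initial surface is flat, and there are eight arbitrarily weak vortices at depth at least one. At a time $T$, two of them arrive at the same point of the surface. The slope stays small, while the curvature blows up like $(T-t)^{-2/9}$ and the surface velocity like $(T-t)^{-1/9}$. The limiting surface is exactly of class $C^{1,3/5}$. No external force is used. The vortices are steered by a small dipole which belongs to the solution and bounces between them infinitely many times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the formation of singularities for two-dimensional gravity-capillary water waves of infinite depth that carry finitely many point vortices. We show that the vortices can run into the free surface in finite time and make it singular.

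We identify the plane with $\mathbb C$. A fluid of density one fills the region $\Omega_t$ below an asymptotically flat curve $\Gamma_t$. Its velocity $\mathbf v$ and pressure $p$ satisfy
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla p-g\mathbf e_y &&\text{in }\Omega_t\setminus\{z_1,\dots,z_N\},\\
&\operatorname{div}\mathbf v=0,\qquad \operatorname{curl}\mathbf v=\sum_{j=1}^N\lambda_j\delta_{z_j(t)} &&\text{in }\Omega_t .
\end{aligned}\right.
\end{equation}
The curve $\Gamma_t$ moves with the fluid, and on it $p=-\sigma\mathbf H$, where $\mathbf H$ is the curvature. Here $g\ge0$ is the gravity and $\sigma>0$ is the surface tension. With $\gamma_j=\lambda_j/2\pi$, the velocity splits as
\[
\mathbf v(t,x)=\cU(t,x)+\sum_j\frac{i\gamma_j}{\ov{x-z_j}},
\]
where $\cU$ is antiholomorphic in $\Omega_t$ and decays at infinity. The vortices obey the Helmholtz--Kirchhoff law \cite{MP},
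\begin{equation}\label{HK}
\dot z_j=\cU(t,z_j)+\sum_{k\ne j}\frac{i\gamma_k}{\ov{z_j-z_k}} .
\end{equation}

Traveling waves for this model and their stability have been studied in, for instance, \cite{SWZ,VWW}. The study of the Cauchy problem began with Su \cite{Su1}, who treated gravity waves. He proved local well-posedness, and a cubic lifespan when a symmetric pair of vortices travels downward. He later showed that a rising pair can destroy the Taylor sign condition \cite{Su2}. For $\sigma>0$, Wan \cite{Wan} proved local well-posedness with a blow-up criterion. For pure capillary waves, Wan also obtained a cubic lifespan for a symmetric pair that either descends or starts very deep. Recently Su, Su and Wang \cite{SSW} obtained global gravity waves above a retreating pair.

The long-time results above rest on keeping the vortices away from $\Gamma_t$, and the continuation criterion of \cite{Su1} contains the distance from the vortices to the surface. This leaves two basic questions. Can this distance vanish in finite time? Can the vortices make an initially smooth surface singular?

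We recall what is known in neighboring problems. Three vortices in the plane can collide with each other \cite{Aref}, but Yang \cite{Yang} proved that three vortices never reach a straight rigid wall. In the splash singularities of \cite{CCFGG,CS}, a free surface touches itself while it remains smooth. In \cite{CWW,LY}, a cavity in the fluid collapses. The closest result on curvature blow-up is due to Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez, G\'omez-Serrano and Pasquariello \cite{CCGGP}. They construct self-similar irrotational capillary waves that form a corner. Those waves are asymptotic to a wedge, and their smoothness is local in space. To our knowledge, no earlier result answers either question for \eqref{Euler}--\eqref{HK}. We answer both in the affirmative.

\subsection{Water waves in arclength coordinates}

The papers \cite{Su1,Wan} use conformal coordinates. We use arclength and the tangent angle instead, following Hou--Lowengrub--Shelley \cite{HLS} and Ambrose \cite{Amb}. In these variables the capillary term has constant coefficients.

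Let $z(t,s)$ parametrize $\Gamma_t$ from left to right, with $z_s=e^{i\theta}$. Write the velocity on $\Gamma_t$ as $(U+iV)e^{i\theta}$, so that $U$ is tangential and $V$ is normal. Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$, and put
\[
\cC w(s)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{z_s(s)\,w(s')}{z(s)-z(s')}\,ds',\qquad \cK=\cC-H .
\]
The water wave system consists of \eqref{HK} and
\begin{equation}\label{WW}
\left\{\begin{aligned}
&z_t=(c+iV)e^{i\theta},\qquad c(s)=\int_{-\infty}^sV\theta_s\,ds',\\
&\theta_t=V_s+c\,\theta_s,\\
&U_t=\sigma\theta_{ss}-g\sin\theta+\partial_s\Big(cU+\frac{V^2-U^2}{2}\Big),
\end{aligned}\right.
\end{equation}
where $V$ and $\cU$ are determined by
\begin{gather}
V=HU+\Re\,\cK(U-iV)+f,\qquad f=2\Re\sum_j\frac{\gamma_jz_s}{z-z_j},\label{Vdef}\\
\ov{\cU(x)}=\frac1{2\pi i}\int\frac{(U-iV)(s)}{x-z(s)}\,ds .\label{Udef}
\end{gather}
We check in Section \ref{s:derive} that solutions of this system solve the free boundary problem.

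\subsection{Main results}

\begin{theorem}\label{t:main}
Let $g\ge0$ and $\sigma,\mu,\epsilon>0$. Let $N=8$ and
\[
(\lambda_1,\dots,\lambda_8)=\mu\,(1,-1,64,64,-64,-64,8,-8).
\]
There exist $T\in(0,\epsilon)$ and a solution of the water wave system on $[0,T)$ with the following properties.
\begin{enumerate}
\item Initial data: $\Gamma_0=\R$, $U(0)=0$, $\Im z_j(0)\le-1$ for all $j$, and $\|V(0)\|_{H^k}\le C_k\mu$ for all $k$, where $C_k$ depends only on $k$.
\item Regularity before $T$: for $t<T$ the vortices are distinct points of $\Omega_t$, and $\Gamma_t$ is the graph of a real analytic function $\eta(t,\cdot)$ with $|\eta_x|\le\epsilon$. Moreover $\eta,U,V\in C([0,T);H^k)$ for all $k$.
\item Collision: as $t\nearrow T$, $\eta(t)$ converges in $C^1$ to a function $\eta_T$. Both $z_1(t)$ and $z_2(t)$ converge to one point $z_*$ of its graph, and
\[
\operatorname{dist}(z_j(t),\Gamma_t)\approx(T-t)^{5/9},\qquad j=1,2 .
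\]
\item Blow-up: as $t\nearrow T$,
\[
\|\eta_{xx}(t)\|_{L^\infty}\approx(T-t)^{-2/9},\qquad \|V(t)\|_{L^\infty}\approx(T-t)^{-1/9}.
\]
\item Limiting surface: $\eta_T\in C^{1,3/5}$, and $\eta_T$ is not of class $C^{1,\alpha}$ near $\Re z_*$ for any $\alpha>3/5$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Both $\mu$ and $\epsilon$ are arbitrary. Hence the time for which the surface stays regular cannot be bounded below in terms of the surface data and the strengths and depths of the vortices. In this sense the small data theorem of \cite{Wan} does not extend to general configurations. What is large in our data is $\max_{j\neq k}|\lambda_j|/|z_j-z_k|$.
\item The other vortices also behave singularly at time $T$. The vortices $z_3,z_4$ collide in the interior. The vortices $z_7,z_8$ approach each other and have no limit.
\item The data are found by a nested interval argument. We do not claim that the singularity is stable, or that the number of vortices and the exponents are optimal. Whether one or two vortices alone can reach the surface remains open.
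\end{enumerate}
\end{remark}

We describe the mechanism. Six of the vortices sit near the corners of a square. The \emph{pair} $z_1,z_2$ is at the top corner, just below the surface. The \emph{binary} $z_3,z_4$ is at the bottom corner, and the \emph{anchors} $z_5,z_6$ are at the other two. The last two vortices form a tiny and very fast dipole, which we call the \emph{shuttle}. When the shuttle meets one of the six, it can leave in any direction, depending on the impact parameter. By adjusting one parameter in the initial data, we can therefore prescribe its whole itinerary.

Suppose the shuttle spends a fraction $\alpha$ of its time traveling between $z_j$ and $z_k$. Then these two vortices interact as if $\gamma_j\gamma_k$ were replaced by $\gamma_j\gamma_k+\alpha\gamma_7^2$. We use this in three ways.
\begin{itemize}
\item Trips between $z_1$ and $z_2$ reverse the self-propulsion of the pair. It rises, although its impulse points downward.
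\item Trips between $z_1$ and the anchors remove this impulse. The pair then shrinks faster than its depth. This keeps the slope small but lets the curvature blow up.
\item Trips between the anchors and the binary tighten the binary. The energy for this comes from the shuttle, which shrinks and speeds up. It thus makes infinitely many trips in finite time.
\end{itemize}

The use of a small messenger body comes from the non-collision singularities of celestial mechanics, see Mather--McGehee \cite{MM}, Gerver \cite{Ger} and Xia \cite{Xia}. Dorsz and Glass \cite{DG} steer point vortices with one rapidly moving vortex, which in their work is driven from outside. The scattering of a dipole by a vortex is classical \cite{Aref}. Our analytic norms are a variant of those of Duchon--Robert \cite{DR}, and Lemma \ref{l:K} is close to the multilinear estimates of \cite{CCGS}.

\subsection{The organization of the paper}

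Section \ref{s:prelim} introduces the norms, proves three basic estimates and justifies \eqref{WW}. In Section \ref{s:est} we control the surface as long as the vortices satisfy some geometric conditions, however fast they move. Section \ref{s:shuttle} shows that the shuttle can be sent from one vortex to another. In Section \ref{s:collision} we choose the itinerary by feedback and prove Theorem \ref{t:main}.

\section{Preliminaries and derivation of the system}\label{s:prelim}

\subsection{Conventions and norms}

Until the final rescaling, the strengths are
\[
(\gamma_1,\dots,\gamma_8)=\big(\tfrac18,-\tfrac18,8,8,-8,-8,1,-1\big),
\]
time runs over $[t_0,0)$, and
\[
\tau=-t,\qquad d=\tau^{5/9},\qquad \rho=d/10 .
\]
We write $\tau_0,d_0$ for the values at $t_0$. Implicit constants depend only on $g$ and $\sigma$, and $\tau_0$ is taken small. The symbol $o(1)$ denotes a quantity that tends to zero with $\tau_0$, uniformly in all other variables. We have $\tau=d^{9/5}$, $|\dot\rho|\approx d^{-4/5}$, and
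\begin{equation}\label{ints}
\int_t^0d^{-a}\,dt'\approx d^{\frac95-a}\quad\big(a<\tfrac95\big),\qquad
\int_{t_0}^td^{-a}\,dt'\lesssim d^{\frac95-a}\quad\big(a>\tfrac95\big).
\end{equation}

Write $u(s)=\int e^{is\xi}\hat u(\xi)\,d\xi$ and $\langle\xi\rangle=1+|\xi|$. For $0\le m\le\frac32$ define the time-dependent norms
\[
|u|_m=\int e^{\rho|\xi|}\langle\xi\rangle^m\,d|\hat u|(\xi),\qquad
\|u\|_m=\int_\R\big\|e^{\rho|\xi|}\langle\xi\rangle^m\hat u\big\|_{L^2(y,y+1)}\,dy .
\]
In the first norm $\hat u$ may be a measure. We have $|u|_m\le\|u\|_m$ and, for integers $k\ge m$,
\begin{equation}\label{embed}
\|\partial_s^ku\|_{L^\infty}+\|\partial_s^ku\|_{L^2}\lesssim\rho^{m-k}\|u\|_m .
\end{equation}
Minkowski's inequality gives
\[
\|uv\|_0\le|u|_0\|v\|_0,\qquad \|uv\|_m\lesssim|u|_m\|v\|_0+|u|_0\|v\|_m ,
\]
and the same bounds hold with $|\cdot|$ throughout. Power series in a function with small $|\cdot|_0$ norm are estimated term by term. In particular, $\omega:=e^{i\theta}-1$ satisfies $\|\omega\|_m\lesssim\|\theta\|_m$ when $\|\theta\|_0$ is small.

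The decrease of $\rho$ gains one derivative. Suppose that
\begin{equation}\label{pointwise}
|\hat\bu(t,\xi)|\le|\hat\bu(t_1,\xi)|+\int_{t_1}^t|\hat\cN(t',\xi)|\,dt',\qquad t_1\le t\le t_2 .
\end{equation}
Since $\int_{t'}^0|\dot\rho(t)|\langle y\rangle e^{-(\rho(t')-\rho(t))|y|}\,dt\lesssim1$ for all $y$, it follows that
\begin{equation}\label{smoothing}
\sup_{[t_1,t_2]}\|\bu\|_0+\int_{t_1}^{t_2}|\dot\rho|\,\|\bu\|_1\,dt\lesssim\|\bu(t_1)\|_0+\int_{t_1}^{t_2}\|\cN\|_0\,dt .
\end{equation}

\subsection{Multilinear estimates}

In this subsection $\|\theta\|_0$ is small. The surface is then the graph of a function $\eta$ with small slope, and we define the depth of a point $x\in\mathbb C$ by
\[
D(x)=\eta(\Re x)-\Im x .
\]
It is comparable to the distance from $x$ to the surface. The first lemma says that all derivatives of $\cK w$ fall on $\theta$.

\begin{lemma}\label{l:K}
We have $\|\cK w\|_m\lesssim\|\theta\|_m\|w\|_0$.
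\end{lemma}

\begin{proof}
The kernel of $\pi\cK$ is
\[
\partial_s\log\frac{z(s)-z(s')}{s-s'}=\partial_s\log\Big(1+\int_0^1\omega\big(s'+a(s-s')\big)\,da\Big).
\]
Expand the logarithm, and let $\cK_n$ be the term of degree $n$ in $\omega$. For $k\in\R^n$, let $\varphi_k$ be the density of $a\cdot k$ when $a$ is uniformly distributed in $[0,1]^n$. Then
\[
\widehat{\cK_nw}(\xi)=\frac{2i(-1)^{n-1}}{n}\int_{\R^n}\xi\,\varphi_k(\xi)\prod_{j=1}^n\hat\omega(k_j)\;\hat w\Big(\xi-\sum_jk_j\Big)\,dk .
\]
We have $\varphi_k\le1/\max|k_j|$, and $\varphi_k$ is supported in $|\xi|\le\sum|k_j|$. Hence $|\xi|\varphi_k(\xi)\le n$. On the support, $e^{\rho|\xi|}\langle\xi\rangle^m\le n^m\max\langle k_j\rangle^m\prod e^{\rho|k_j|}$. Therefore
\[
\|\cK_nw\|_m\le2n^{m+1}|\omega|_0^{n-1}|\omega|_m\|w\|_0,
\]
and we sum in $n$.
\end{proof}

\begin{lemma}\label{l:c}
Let $c=\int_{-\infty}^sV\theta_s$ and $m\in\{0,\frac12\}$. Then
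\[
\|c\|_{L^\infty}\lesssim\rho^{-\frac12}\|V\|_0\|\theta\|_{\frac12},\qquad
\|cw\|_m\lesssim\rho^{-\frac12}\|V\|_0\|\theta\|_{\frac12}\|w\|_m .
\]
\end{lemma}

\begin{proof}
The first bound follows from Cauchy--Schwarz and \eqref{embed}. Split $c=c^{lo}+c^{hi}$ smoothly, with spectra in $|\xi|\le2$ and $|\xi|\ge1$. Multiplication by $c^{lo}$ is bounded on $L^2$ by $C\|c\|_{L^\infty}$ and shifts frequencies by at most $2$. So it satisfies the second bound. For the other part,
\[
|c^{hi}|_{\frac12}\lesssim\iint e^{\rho|\xi|}\langle\xi\rangle^{-\frac12}|k|\,|\hat\theta(k)|\,|\hat V(\xi-k)|\,dk\,d\xi .
\]
If $|\xi|\ge|k|/2$, then $\langle\xi\rangle^{-1/2}|k|\lesssim\langle k\rangle^{1/2}$. Otherwise $|\xi|\le|\xi-k|$, and we use $|k|\lesssim\rho^{-1/2}\langle k\rangle^{1/2}e^{\rho|k|}$. Thus $|c^{hi}|_{1/2}\lesssim\rho^{-1/2}\|V\|_0\|\theta\|_{1/2}$.
\end{proof}

\begin{lemma}\label{l:pole}
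If $D=D(x)\in[d/4,10]$ and $1\le n\le3$, then
\[
\|(z-x)^{-n}\|_m\lesssim D^{-n}\big(D^{-m}+\|\theta\|_m\big).
\]
\end{lemma}

\begin{proof}
Define $s_x$ by $\Re z(s_x)=\Re x$. Put $y=s-s_x$ and $\omega_x(s)=\int_0^1\omega(s_x+ay)\,da$. Then
\begin{equation}\label{factor}
z-x=(y+iD)\Big(1+\omega_x\,\frac{y}{y+iD}\Big).
\end{equation}
The dilations in $\omega_x$ decrease frequencies, so $|\omega_x|_m\le|\omega|_m$. The Fourier transform of $(y+iD)^{-n}$ is bounded by $|\xi|^{n-1}e^{-D|\xi|}$, and $\rho\le D/2$. Hence $\|(y+iD)^{-n}\|_m\lesssim D^{-n-m}$ and $|y/(y+iD)|_m\lesssim D^{-m}$. It remains to expand the power $-n$ of the second factor of \eqref{factor}.
\end{proof}

\subsection{Derivation of the system}\label{s:derive}

By Lemma \ref{l:K}, equation \eqref{Vdef} determines $V$ through a Neumann series. Let a solution of \eqref{HK}--\eqref{Udef} be given, with $\|\theta\|_0$ small. Put
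\[
w=U-iV,\qquad w^{rot}=-iz_s\sum_j\frac{\gamma_j}{z-z_j},\qquad R=w+i\cC w-2w^{rot}.
\]
The Plemelj formulas give $(i\cC)^2=I$. They also give $i\cC w^{rot}=w^{rot}$, because the poles $z_j$ lie below the curve. Hence $R=i\cC R$. Equation \eqref{Vdef} says that $R$ is real. Taking real parts, we get $R=-\Im\,\cK R$, and so $R=0$ by Lemma \ref{l:K}.

By the Plemelj formulas again, the trace of $z_s\ov{\mathbf v}$ on $\Gamma_t$ is $\frac12(w-i\cC w)+w^{rot}=w$. So the velocity on $\Gamma_t$ is indeed $(U+iV)e^{i\theta}$, and the first line of \eqref{WW} is the kinematic condition. Its derivative in $s$ is equivalent to $c_s=V\theta_s$ together with the second line.

Let $\phi$ be a velocity potential. It is multivalued, but $\phi_t$ is single valued. The pressure $p=-\phi_t-\frac12|\mathbf v|^2-gy$ then solves \eqref{Euler}. The function $\psi=\phi(t,z(t,s))$ satisfies $\psi_s=U$ and $\psi_t=\phi_t+cU+V^2$. So the third line of \eqref{WW} says that $p+\sigma\theta_s$ is constant along $\Gamma_t$. Since $\theta_s=\mathbf H$, subtracting a function of time from $p$ gives the dynamic condition.

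\section{Estimates for the free surface}\label{s:est}

\subsection{The nonlinear terms}

A state of the system consists of $\theta$, $U$, the point $z|_{s=0}$ and the positions $z_j$. We set
\[
A=\|\theta\|_{\frac12}+\|U\|_0,\qquad B=\|\theta\|_{\frac32}+\|U\|_1 ,
\]
and fix a small $A_0>0$ such that the estimates of Section \ref{s:prelim} apply when $A<A_0$.

\begin{definition}
A state is \emph{admissible} at time $t$ if $A<A_0$, $\big|z|_{s=0}\big|<1$, the vortices are distinct, and
\begin{gather*}
|z_j|<3\ \text{ and }\ D(z_j)>d/2\quad(1\le j\le 8),\qquad D(z_j)>1/2\quad(3\le j\le6),\\
|z_1-z_2|<2\tau,\qquad|z_7-z_8|<2\tau .
\end{gather*}
\end{definition}

Let $|\partial|$ and $\langle\partial\rangle$ be the multipliers with symbols $|\xi|$ and $\langle\xi\rangle$. For $\bu=(\sqrt\sigma\langle\partial\rangle^{1/2}\theta,\,U)$, the last two lines of \eqref{WW} become
\begin{equation}\label{bu}
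\bu_t=\sqrt\sigma\,|\partial|\langle\partial\rangle^{\frac12}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\bu+\cN,
\end{equation}
where
\[
\cN=\Big(\sqrt\sigma\langle\partial\rangle^{\frac12}\big[(V-HU)_s+c\theta_s\big],\ \ \sigma|\partial|\theta-g\sin\theta+cU_s+UV\theta_s+\tfrac12(V^2-U^2)_s\Big).
\]
The linear flow preserves $|\hat\bu(\xi)|$, so \eqref{pointwise} holds.

For a $C^1$ family of states depending on a real parameter $\nu$, we write $\delta=\partial_\nu$. Let $A',B'$ be the norms $A,B$ of $(\delta\theta,\delta U)$, and let
\[
Z'=\sup_{|s|\le10}|\delta z(s)|,\qquad E=A'+\frac{Z'}d+\frac{\max_j|\delta z_j|}{\tau}.
\]

\begin{lemma}\label{l:nonlin}
For admissible states,
\begin{align}
\|V\|_0&\lesssim d^{-\frac15},& \|c\|_{L^\infty}&\lesssim d^{-\frac7{10}},& \|\cN\|_0&\lesssim d^{-\frac7{10}}(d^{-1}+B),\label{N1}\\
\|\delta V\|_0&\lesssim d^{-\frac15}E,& \|\delta c\|_{L^\infty}&\lesssim d^{-\frac7{10}}E,& \|\delta\cN\|_0&\lesssim d^{-\frac7{10}}\big((d^{-1}+B)E+B'\big).\label{N2}
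\end{align}
For fixed $x$ with $|x|\le5$ and $D(x)\ge d/4$, and for $0\le k\le2$,
\begin{equation}\label{field}
|\nabla^k\cU(x)|\lesssim d^{-\frac7{10}-k},\qquad|\nabla\cU(x)|\lesssim d^{-\frac65},\qquad|\delta\nabla^k\cU(x)|\lesssim d^{-\frac7{10}-k}E .
\end{equation}
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{dipole}
\frac1{z-z_1}-\frac1{z-z_2}=\int_{z_2}^{z_1}\frac{dx}{(z-x)^2}
\end{equation}
and its analogue for $z_7,z_8$. The other four vortices have depth greater than $\frac12$. Since $\tau d^{-2}=d^{-1/5}$, Lemma \ref{l:pole} gives $\|f\|_m\lesssim d^{-1/5}(d^{-m}+\|\theta\|_m)$. Then \eqref{Vdef} and Lemma \ref{l:K} give $\|V\|_0\lesssim d^{-1/5}$ and
\[
\|V-HU\|_m\lesssim d^{-\frac15}\big(d^{-m}+\|\theta\|_m\big).
\]
By Lemma \ref{l:c}, $c$ is $O(d^{-7/10})$ in $L^\infty$ and as a multiplier on $\|\cdot\|_0$ and $\|\cdot\|_{1/2}$. Therefore
\begin{gather*}
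\|V-HU\|_{\frac32}\lesssim d^{-\frac{17}{10}}+d^{-\frac15}B,\qquad\|c\theta_s\|_{\frac12}+\|cU_s\|_0\lesssim d^{-\frac7{10}}B,\\
\|UV\theta_s\|_0+\|(V^2-U^2)_s\|_0\lesssim d^{-\frac25}(d^{-1}+B).
\end{gather*}
The two remaining terms of $\cN$ are $O(B)$. This proves \eqref{N1}.

We turn to the variations. In the notation of \eqref{factor},
\[
\delta z(s)=(\delta z)(s_x)+y\int_0^1(\delta\omega)(s_x+ay)\,da .
\]
By \eqref{factor}, $y(z-x)^{-n-1}$ obeys the same bound as $(z-x)^{-n}$. Hence, for fixed $x$ and $n\le2$,
\[
\|\delta(z-x)^{-n}\|_m\lesssim D^{-n}\Big(\big(D^{-m}+\|\theta\|_m\big)\big(A'+Z'/D\big)+\|\delta\theta\|_m\Big).
\]
We apply this in \eqref{dipole} with the $z_j$ frozen. The variation of each $z_j$ is estimated separately, and contributes at most $Cd^{-2}(d^{-m}+\|\theta\|_m)|\delta z_j|$ to $\|\delta f\|_m$. Differentiating the series in Lemma \ref{l:K} gives $\|(\delta\cK)w\|_m\lesssim(\|\delta\theta\|_m+\|\theta\|_mA')\|w\|_0$. Together, these bounds yield
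\[
\|\delta(V-HU)\|_m\lesssim d^{-\frac15}\Big(\big(d^{-m}+\|\theta\|_m\big)E+\|\delta\theta\|_m\Big),
\]
first for $m=0$ and then for all $m$. Since $c$ is bilinear in $(V,\theta)$, the Leibniz rule gives \eqref{N2}.

Finally, \eqref{field} follows by differentiating \eqref{Udef}. We use the $L^\infty$ norm of $U-iV$ for the middle bound, and Cauchy--Schwarz for the other two. In the region $|s|>10$ we use $|\delta z(s)|\le Z'+|s|A'$.
\end{proof}

\subsection{Existence and a priori estimates}

All solutions below start from a flat surface:
\begin{equation}\label{flat}
z(t_0,s)=s,\qquad\theta(t_0)=0,\qquad U(t_0)=0 .
\end{equation}
For a family of such solutions, let
\[
M(t)=\sup_{t_0\le t'\le t}\ \max_j|\delta z_j(t')| .
\]

\begin{proposition}\label{p:surface}
Admissible data of the form \eqref{flat} give a unique local solution, which is $C^1$ in the initial positions of the vortices. As long as it is admissible,
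\begin{equation}\label{apriori}
A(t)+\int_{t_0}^t|\dot\rho|B\,dt'\lesssim d_0^{\frac1{10}},\qquad\|z_t\|_{L^\infty}\lesssim d^{-\frac7{10}},\qquad\|z-s\|_{L^\infty}\lesssim d_0^{\frac{11}{10}},
\end{equation}
and
\begin{equation}\label{var}
E(t)\lesssim M(t)/\tau .
\end{equation}
The solution continues past a time $t_1<0$ if the conditions on the vortices in the definition of admissibility hold uniformly on $[t_0,t_1)$.
\end{proposition}

\begin{proof}
We start from an admissible state at any time $t_1$, and apply Duhamel's formula to \eqref{bu}, to \eqref{HK} and to the equation for $z(t,0)$. We use the norm
\[
\sup_{[t_1,t_2]}\Big(\|\bu\|_0+|z(t,0)|+\sum_j|z_j|\Big)+\int_{t_1}^{t_2}|\dot\rho|\,\|\bu\|_1\,dt .
\]
The key inequality is
\begin{equation}\label{key}
d^{-\frac7{10}}\lesssim d_0^{\frac1{10}}|\dot\rho| .
\end{equation}
By \eqref{smoothing}, \eqref{key} and Lemma \ref{l:nonlin}, the differential of the Duhamel map has norm at most
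\[
Cd_0^{1/10}+C_1\int_{t_1}^{t_2}(1+B)\,dt .
\]
Here $C_1$ depends on $t_1$ and on the distances between the vortices. This is less than $\frac12$ on a small ball around the linear evolution of the data, if $t_2$ is close to $t_1$. The image of the center of the ball tends to the center as $t_2\to t_1$. So the map is a contraction of the ball. The nonlinear terms are given by convergent power series, so the fixed point is $C^1$ in the data.

By \eqref{smoothing}, \eqref{N1}, \eqref{ints} and \eqref{key},
\[
A(t)+\int_{t_0}^t|\dot\rho|B\,dt'\lesssim\int_{t_0}^td^{-\frac7{10}}(d^{-1}+B)\,dt'\lesssim d_0^{\frac1{10}}\Big(1+\int_{t_0}^t|\dot\rho|B\,dt'\Big).
\]
This gives the first bound in \eqref{apriori}, and the other two follow from \eqref{N1}. In particular $\|\cN\|_0$ is integrable in time. So the solution has an admissible limit at a time $t_1$ as in the statement, and it can be restarted there.

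Similarly, \eqref{N2} gives, after absorbing the term with $B'$,
\[
A'(t)\lesssim\int_{t_0}^td^{-\frac7{10}}(d^{-1}+B)E\,dt',\qquad Z'(t)\lesssim\int_{t_0}^td^{-\frac7{10}}E\,dt' .
\]
Let $E^*=\sup_{[t_0,t]}\tau E$. Since $\tau$ decreases, the first inequality gives $\tau A'\lesssim d_0^{1/10}E^*$. The second gives
\[
\frac{\tau Z'}d\lesssim d^{\frac45}E^*\int_{t_0}^td^{-\frac52}\,dt'\lesssim d^{\frac1{10}}E^* .
\]
Hence $E^*\le o(1)E^*+M(t)$, which proves \eqref{var}.
\end{proof}

\section{The motion of the shuttle}\label{s:shuttle}

We call $z_1,\dots,z_6$ the \emph{main vortices}. For the shuttle, and a chosen main vortex $z_k$, set
\[
X=\frac{z_7+z_8}2,\qquad n=-i(z_7-z_8),\qquad\zeta=\frac{X-z_k}{n}.
\]
An isolated shuttle has size $|n|$ and velocity $1/\bar n$. The number $\Im\zeta$ is its impact parameter with respect to $z_k$, measured in units of $|n|$.

\subsection{Scattering by one vortex}

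Consider $z_k,z_7,z_8$ alone in the plane, and let $\kappa=\gamma_k$. We have $z_{7}-z_k=n(\zeta+\frac i2)$ and $z_{8}-z_k=n(\zeta-\frac i2)$. With $q=(\bar\zeta^2+\frac14)^{-1}$, the equations of motion give
\[
\dot z_k=\frac q{\bar n},\qquad\dot X=\frac{1+i\kappa\bar\zeta q}{\bar n},\qquad\dot n=\frac{i\kappa q}{\bar n}.
\]
Thus $z_k+in/\kappa$ is constant, and
\begin{equation}\label{three}
\dot\zeta=\frac{F(\zeta)}{|n|^2},\qquad\frac d{dt}\log n=\frac{G(\zeta)}{|n|^2},\qquad F=1-(1-2\kappa\Im\zeta)q,\qquad G=i\kappa q .
\end{equation}
The next lemma provides a family of orbits on which the deflection angle $\Phi$ takes every value modulo $2\pi$, in a nondegenerate way.

\begin{lemma}\label{l:scatter}
Let $\kappa\ne0$. There are a compact interval $J$, an open interval $J'\supset J$, an open set $\mathcal S\subset\mathbb C$, and smooth functions $u,\beta:\mathcal S\to\R$, $\Psi:\mathcal S\to\mathbb C$ and $\Phi:J'\to\R$ with the following properties.
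\begin{enumerate}
\item The set $\mathcal S$ lies in a horizontal strip, at positive distance from $\pm\frac i2$. The map $(u,\beta):\mathcal S\to\R\times J'$ is a diffeomorphism. This map, its inverse and $\Psi$ have bounded first and second derivatives. The functions $u-\Re\zeta$ and $\Psi$ are bounded.
\item Along solutions of \eqref{three} in $\mathcal S$, the quantities $\beta$ and $n_+:=ne^{\Psi}$ are constant, and $\dot u=|n_+|^{-2}$.
\item Let $e$ be $\beta-\Im\zeta$ for $|u|\ge1$, or $\Psi$ for $u\ge1$, or $\Psi-i\Phi(\beta)$ for $u\le-1$. Then $|e|+|\partial_\beta e|+|u\,\partial_ue|\lesssim|u|^{-1}$.
\item $\Phi'\neq0$ on $J$, and $\Phi(J)$ has length at least $4\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $(\kappa,\zeta,n)\mapsto(-\kappa,\bar\zeta,\bar n)$ preserves \eqref{three}, so we assume $\kappa>0$. Write $\zeta=x+iy$. For $2\kappa y<1$, define $\mathcal I$ and $\beta$ by
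\[
\mathcal I=\log(1-2\kappa y)+2\kappa\log\left|\frac{\zeta+i/2}{\zeta-i/2}\right|=\log(1-2\kappa\beta).
\]
Direct differentiation gives
\[
F=\frac{i(1-2\kappa y)}{2\kappa}\,(\mathcal I_x+i\mathcal I_y).
\]
So $\beta$ is a first integral, and the zeros of $F$ are the critical points of $\mathcal I$.

\emph{The orbits.} For fixed $y<0$, $\mathcal I$ is even in $x$, $\mathcal I_x$ has the sign of $x$, and $\mathcal I\to\log(1-2\kappa y)$ as $|x|\to\infty$. On the axis $x=0$, $\mathcal I$ is negative for $-\frac12<y<0$. As $y$ decreases from $-\frac12$, it increases from $-\infty$ to $+\infty$ with nonzero derivative. Hence, for each $\beta<0$, the level set of $\beta$ in $\{y<0\}$ is one regular curve. It crosses the imaginary axis once, and is asymptotic to $y=\beta$ at both ends. It is a single orbit of $F$, along which $x$ goes from $-\infty$ to $+\infty$.

Near the real axis,
\[
\mathcal I=2\kappa y\Big(\frac1{x^2+1/4}-1\Big)+O(y^2).
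\]
So the only zeros of $F$ on that axis are the nondegenerate saddles $\pm\frac{\sqrt3}2$, where $G=i\kappa$. As $\beta\nearrow0$, the orbits converge to the two half-lines $\pm x\ge\frac{\sqrt3}2$, together with a regular arc in $\{y<0\}$ that joins the saddles.

Let $\Psi(\zeta)$ be the integral of $G$ along the forward orbit of $F$ starting at $\zeta$. Let $\Phi(\beta)$ be the integral of $\Im G$ along the whole orbit. In a horizontal strip, $F-1$ and $G$ are $O(x^{-2})$ together with all their derivatives. Hence these integrals converge and depend smoothly on the orbit.

\emph{Proof of (4).} Near a saddle, the Morse lemma gives coordinates in which our orbits are the curves $x_1x_2=a$, where $a=|\beta|$ and $x_1,x_2>0$. In these coordinates $F$ is a smooth positive multiple of $x_1\partial_1-x_2\partial_2$. The contribution of a small box $[0,r_0]^2$ to $\Phi$ has the form
\[
\varphi(a)=\int_{a/r_0}^{r_0}K\Big(x_1,\frac a{x_1}\Big)\frac{dx_1}{x_1},
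\]
with $K$ smooth and $K(0,0)>0$. Therefore, as $a\to0$,
\[
a\varphi'(a)=-K\Big(\frac a{r_0},r_0\Big)+\int_{a/r_0}^{r_0}\partial_2K\Big(\frac a{x_2},x_2\Big)\,dx_2\longrightarrow-K(0,0).
\]
The contribution of the rest of the orbit is $C^1$ up to $\beta=0$. So $|\beta|\Phi'(\beta)$ has a positive limit as $\beta\nearrow0$. We can thus choose $J$ as in (4), with $J'$ compactly contained in $(-\infty,0)$. Let $\mathcal S$ be the union of the orbits with $\beta\in J'$.

\emph{Proof of (1)--(3).} By the definition of $\Psi$, $n_+$ is constant. Along the flow of $F$, the derivative of $\log(1-2\kappa y)$ is $2\kappa\Im q=-2\Re G$. Hence $\Re G$ has integral zero along each orbit, and
\[
e^{2\Re\Psi}=\frac{1-2\kappa y}{1-2\kappa\beta}=\left|\frac{\zeta-i/2}{\zeta+i/2}\right|^{2\kappa}.
\]
Let $u$ be the time along the vector field $e^{2\Re\Psi}F$, counted from the imaginary axis. Then (2) holds. In the strip this field is $1+O(x^{-2})$, and $\partial_u\Psi=-e^{2\Re\Psi}G=O(x^{-2})$. Both estimates hold with all derivatives. Integration in $u$ gives (1) and (3).
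\end{proof}

We write $J_k$ for the interval $J$ that corresponds to $\kappa=\gamma_k$.

\subsection{Sending the shuttle to the next vortex}

We return to the full system. We use the scales
\[
\ell=\tau^{128-\frac1{64}},\qquad r=\ell^{\frac25},\qquad\Lambda=\tau^{-6}\le\ell^{-\frac1{20}} .
\]
The intended size of the shuttle is $\ell$, and the intended depth of the pair is
\[
d_*=d+\frac1{100}\Big(\frac{2\tau}{\tau_0}-1\Big)_+ .
\]
Let
\[
e_1=z_1-z_2-\tau,\qquad e_2=D(z_1)-d_*,\qquad e_3=|z_3-z_4|-\tau^2 .
\]
We will maintain the bounds
\begin{gather}
|e_1|,\ |e_2|,\ |e_3|\le2\tau^5,\label{H1}\\
|\Re z_1|,\ \ \big|\tfrac12(z_3+z_4)+2i\big|,\ \ |z_5+1+i|,\ \ |z_6-1+i|\ \le\ d_0,\label{H2}\\
\tfrac9{10}\ell\le|n|\le\tfrac{11}{10}\ell .\label{H3}
\end{gather}

\begin{definition}\label{d:aim}
Consider a family of solutions with data \eqref{flat}, indexed by $\nu$ in a compact interval $I$ and admissible on $[t_0,t]$. It is \emph{aimed at $z_k$ at time $t$} if, at that time,
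\begin{enumerate}
\item[(a)] $-2r\le|n|\Re\zeta\le-r/2$, and $\nu\mapsto\Im\zeta$ is a $C^1$ diffeomorphism of $I$ onto $J_k$;
\item[(b)] $M+|\delta\log n|\le\ell^{1/2}|\delta\Im\zeta|$.
\end{enumerate}
An edge $\{k,l\}\subset\{1,\dots,6\}$ is \emph{clear} if, for all $\nu\in I$, the segment $[z_k,z_l]$ has length at least $\tau/2$, lies at depth at least $3d/4$, and has distance at least $\tau^2/4$ from the other main vortices.
\end{definition}

Condition (b) is a cone condition. Integrating it and using \eqref{var}, we see that in an aimed family
\begin{equation}\label{diam}
\text{the positions $z_j$ and the errors $e_i$ vary over $I$ by }O(\ell^{1/2}/\tau).
\end{equation}
This will let us make one feedback decision for the whole family.

For $j\le6$, let
\[
W_j(x)=\cU(x)+\sum_{m\le6,\ m\ne j}\frac{i\gamma_m}{\ov{x-z_m}},\qquad v_j=W_j(z_j).
\]
Thus $v_j$ is the velocity that $z_j$ would have without the direct action of the shuttle. Suppose that $|x|\le5$, that $D(x)\ge d/4$, and that $x$ has distance at least $\tau^2/8$ from the poles of $W_j$. Then \eqref{field} and \eqref{var} give
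\begin{equation}\label{Wbound}
|W_j|+|\nabla W_j|+|\nabla^2W_j|\lesssim\Lambda,\qquad|\delta W_j|+|\delta\nabla W_j|\lesssim\Lambda M .
\end{equation}

\begin{proposition}\label{p:step}
Let a family be aimed at $z_k$ at time $t$. Suppose that \eqref{H1}--\eqref{H3} hold and that $\{k,l\}$ is clear at that time. Then there are a time $t''$ and a subinterval $I''\subset I$ on which the family is aimed at $z_l$ at time $t''$. We have $\ell\tau\lesssim t''-t\lesssim\ell$. On $[t,t'']$, $|n|\approx\ell$ and the main vortices move by $O(\ell\Lambda)$. Moreover
\begin{gather}
z_j(t'')-z_j(t)=\int_t^{t''}v_j+\mathbf 1_{j=k}\,\frac i{\gamma_k}\big(n(t)-n(t'')\big)+O(\ell^{3/2}),\qquad j\le6,\label{kick}\\
n(t'')=\frac{t''-t}{\ov{z_l(t)-z_k(t)}}+O(\ell^{4/3}).\label{nformula}
\end{gather}
\end{proposition}

\begin{proof}
We freeze $\ell,r,\Lambda$ at time $t$; they change by a factor $1+o(1)$ during the step. We reparametrize so that $\nu=\Im\zeta(t)$. By Proposition \ref{p:surface}, the solutions exist and remain admissible as long as the position estimates below hold. So those estimates follow by the usual continuity argument.

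\emph{Step 1: the encounter.} Let $t'=t+4r\ell$. On $[t,t']$, the equations \eqref{three} hold with the additional terms
\[
R_1=\frac{W_k(z_7)+W_k(z_8)-2W_k(z_k)}{2n}-\zeta R_2,\qquad R_2=\frac{W_k(z_7)-W_k(z_8)}{z_7-z_8},
\]
respectively. We write each difference of values of $W_k$ as an integral of $\nabla W_k$ over a segment. Then \eqref{Wbound} gives
\begin{equation}\label{Rbound}
|R_i|\lesssim\Lambda\langle\zeta\rangle,\qquad|\delta R_i|\lesssim\Lambda\big(|\delta\zeta|+\langle\zeta\rangle(|\delta\log n|+M)\big).
\end{equation}
As long as $\zeta\in\mathcal S$ and $|\zeta|\lesssim r/\ell=\ell^{-3/5}$, Lemma \ref{l:scatter} shows that
\begin{equation}\label{flowbox}
\dot u-|n_+|^{-2},\qquad\dot\beta,\qquad\frac d{dt}\log n_+
\end{equation}
are $O(\Lambda\ell^{-3/5})$. Their integrals over $[t,t']$ are $O(\Lambda\ell^{4/5})$. Hence $\zeta$ stays in $\mathcal S$, $|n|\approx\ell$, and $|\zeta|\lesssim\ell^{-3/5}$. By (a) and \eqref{H3}, at time $t'$ we have
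\[
r\le|n|\Re\zeta\le5r,\qquad|\Im\zeta|\lesssim1 .
\]

We next estimate the variations. At time $t$, (b) gives $|\delta\zeta|\lesssim\ell^{-1/2}$, and we have $-u\approx\ell^{-3/5}$. By Lemma \ref{l:scatter}(3), at that time
\[
|\delta u|\lesssim\ell^{-1/2},\qquad\delta\beta=1+o(1),\qquad\delta\log n_+=i\Phi'(\nu)+o(1).
\]
Let
\[
S=\sup_{[t,t']}\big(\ell^{3/5}|\delta u|+|\delta\beta|+|\delta\log n_+|\big)+\frac{M(t')}r .
\]
Then $|\delta\zeta|+|\delta\log n|\lesssim\ell^{-3/5}S$. By \eqref{Rbound}, the variations of the three quantities \eqref{flowbox} are $O(\Lambda\ell^{-6/5}S)$. Their integrals are $O(\Lambda\ell^{1/5}S)=o(S)$. So $\delta\beta$ and $\delta\log n_+$ change by $o(S)$, and consequently $\ell^{3/5}|\delta u|\lesssim1+o(S)$.

The point $Y=z_k+in/\gamma_k$ satisfies
\begin{equation}\label{Y}
\dot Y=v_k+\frac{W_k(z_7)-W_k(z_8)}{\gamma_k}.
\end{equation}
So the variations of $Y$, and of the main vortices other than $z_k$, change by $O(r\ell\Lambda M)$. The points $z_k,z_7,z_8$ are of the form $Y+n(a_1\zeta+a_2)$, with constants $a_1,a_2$. By Lemma \ref{l:scatter}(3),
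\[
|\delta\log n|\lesssim|\delta\log n_+|+|\delta\beta|+\langle\zeta\rangle^{-2}|\delta u| .
\]
The variations of these three points are therefore bounded by a multiple of
\[
|\delta Y|+\ell|\delta u|+r\big(|\delta\beta|+|\delta\log n_+|\big).
\]
Since $M(t)\le\ell^{1/2}\le r$, we obtain $S\lesssim1+o(S)$, and so $S\lesssim1$. Using Lemma \ref{l:scatter}(3) at time $t'$, we conclude that
\begin{equation}\label{exit}
\delta\log n(t')=i\Phi'(\nu)+o(1),\qquad M(t')\lesssim r .
\end{equation}

\emph{Step 2: the flight.} At time $t'$, let $L=|z_l-z_k|$, and let $\varphi(\nu)$ be a continuous argument of $n/(z_l-z_k)$. We have $\tau\lesssim L\lesssim1$, and $\varphi'=\Phi'+o(1)$ by \eqref{exit}. By Lemma \ref{l:scatter}(4), there is an interval $I'\subset I$ on which $\varphi$ runs over $[-\ell^{1/2},\ell^{1/2}]$ modulo $2\pi$. Its length is $O(\ell^{1/2})$. So, by \eqref{exit}, $\log n(t')$ and the positions vary by $O(\ell^{1/2})$ on $I'$. We restrict $\nu$ to $I'$ and set
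\[
t''=t'+|n|\big(|z_l-X|-r\big),
\]
where the right side is evaluated at time $t'$ for one fixed parameter in $I'$.

Let $\varrho=\min(|X-z_k|,|X-z_l|)$. On $[t',t'']$,
\[
\dot X=\frac1{\bar n}+O(\varrho^{-1}+\Lambda),\qquad\frac d{dt}\log n=O(\varrho^{-2}+\Lambda),\qquad\dot z_j=v_j+O\big(\ell(\varrho^{-2}+\Lambda)\big).
\]
Along a nearly straight flight at speed comparable to $1/\ell$, with $\varrho\ge r/2$, we have
\begin{equation}\label{lineints}
\int(\varrho^{-2}+\Lambda)\,dt\lesssim\frac\ell r=\ell^{\frac35},\qquad\int(\varrho^{-3}+\Lambda)\,dt\lesssim\frac\ell{r^2}=\ell^{\frac15}.
\end{equation}
Hence $\log n$ changes by $O(\ell^{3/5})$, and $X$ stays within $O(\ell^{3/5})$ of uniform motion with velocity $1/\bar n(t')$. Since the edge is clear, this closes the continuity argument.

Let $\tilde\zeta=(X-z_l)/n$. At time $t''$,
\begin{equation}\label{arrive}
|n|\Re\tilde\zeta=-r+O(\ell^{1/2}),\qquad|n|\Im\tilde\zeta=L\sin\varphi+O(\ell^{3/5}).
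\end{equation}
Since $L\ell^{1/2}\gg\ell^{3/5}$, the range of $\Im\tilde\zeta$ on $I'$ contains $J_l$.

Let $\Pi=\sup_{[t',t'']}|\delta\log n|$ and $M=M(t'')$. We differentiate the equations of motion in $\nu$, and use \eqref{Wbound} and \eqref{lineints}. On $[t',t'']$ this gives
\begin{gather*}
|\delta\log n-\delta\log n(t')|\lesssim\ell^{\frac15}M+\ell^{\frac35}\Pi,\qquad|\delta z_j-\delta z_j(t')|\lesssim\ell^{\frac35}M\quad(j\le6),\\
\Big|\delta X-\delta X(t')+\int_{t'}^{\,\cdot}\frac{\ov{\delta\log n}}{\bar n}\Big|\lesssim\ell^{\frac35}M .
\end{gather*}
Together with \eqref{exit}, these inequalities imply $M+\Pi\lesssim1$, and then $\delta\log n=i\Phi'(\nu)+o(1)$ throughout the flight. Since $r=o(L)$, at time $t''$ we find
\[
\delta\Im\tilde\zeta=\Im\frac{\delta X-\delta z_l}n+O\Big(\frac r\ell\Big)=\frac L{|n|}\big(\Phi'(\nu)+o(1)\big).
\]
So $\Im\tilde\zeta$ maps a subinterval $I''\subset I'$ diffeomorphically onto $J_l$. With \eqref{arrive}, this is (a). Since $\ell^{1/2}L/|n|\gg1$, (b) holds as well.

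\emph{Step 3: the displacements.} For $j=k$, \eqref{kick} follows by integrating \eqref{Y} over $[t,t'']$. Indeed, by \eqref{Wbound} and \eqref{lineints}, the last term of \eqref{Y} has integral $O(\ell^{8/5})$. For $j\ne k$, the same bound holds for the integral of the velocity that the shuttle induces at $z_j$.

Finally, the direction of $n(t'')$ is that of $z_l-z_k$ up to $O(\ell^{1/2})$, and
\[
t''-t=|n(t'')|\,L\,\big(1+O(r/L)\big).
\]
Since $r/L\lesssim\ell^{1/3}$, this gives \eqref{nformula}.
\end{proof}

\section{Collision with the free surface}\label{s:collision}

We start from \eqref{flat}, with
\begin{equation}\label{data}
\begin{gathered}
z_1=-id_*(t_0),\quad z_2=z_1-\tau_0,\quad z_{3}=-2i+\tfrac12\tau_0^2,\quad z_{4}=-2i-\tfrac12\tau_0^2,\\
z_5=-1-i,\quad z_6=1-i,\quad n=\ell,\quad X=z_5-r+i\ell\nu,\qquad\nu\in J_5 .
\end{gathered}
\end{equation}
This family is aimed at $z_5$ at time $t_0$. It satisfies \eqref{H1}--\eqref{H3}, with $e_1=e_2=e_3=0$. We will apply Proposition \ref{p:step} infinitely many times, and we call each application a \emph{trip} along the edge $\{k,l\}$.

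\subsection{The size of the shuttle and the averaged motion}

\begin{lemma}\label{l:size}
If \eqref{H1} and \eqref{H2} hold at the end of a trip, then $|n|=(1+o(1))\ell$ at that time. In particular \eqref{H3} holds.
\end{lemma}

\begin{proof}
Let $\mathcal E=\sum_{j<k}\gamma_j\gamma_k\log|z_j-z_k|$, where the sum is over all eight vortices. This quantity is conserved by \eqref{HK} when $\cU=0$. Hence
\[
\dot{\mathcal E}=\sum_{j<k}\gamma_j\gamma_k\,\Re\frac{\cU(z_j)-\cU(z_k)}{z_j-z_k}.
\]
Two vortices can be joined, at depth at least $d/2$, by a path whose length is comparable to their distance. So \eqref{field} gives $|\dot{\mathcal E}|\lesssim d^{-6/5}$, and $\mathcal E(t)=\mathcal E(t_0)+o(1)$ by \eqref{ints}.

At time $t_0$, and at the end of a trip, the shuttle has distance at least $r/2\gg\ell$ from the main vortices. Its interaction with them is therefore $o(1)$. The interaction of the pair with $z_3,\dots,z_6$ is $O(\tau)$. So \eqref{H1} and \eqref{H2} give, for an absolute constant $C_0$,
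\[
\mathcal E=64\log|z_3-z_4|-\frac1{64}\log|z_1-z_2|-\log|n|+C_0+o(1)=\log\frac\ell{|n|}+C_0+o(1).
\]
Since $|n|=\ell$ at time $t_0$, the lemma follows.
\end{proof}

Under \eqref{H1} and \eqref{H2}, the edges $\{1,2\},\{1,5\},\{1,6\},\{5,6\}$ are clear. Indeed, the pair is almost horizontal, the segments from $z_1$ to the anchors descend at almost $45^\circ$, and the slope of the surface is $o(1)$.

The lines from the binary to the two anchors are perpendicular up to $o(1)$. So for at least one anchor $z_{k_*}$, the sine of the angle between that line and $z_3-z_4$ is at least $\frac12$ in absolute value. Then $\{3,k_*\}$ and $\{4,k_*\}$ are also clear. All these statements survive displacements of size $O(\tau^{18})$.

We group the trips into \emph{rounds}. A round starts at a time $t$ at which the family is aimed at $z_5$. We choose numbers $\alpha_{jk}=\alpha_{kj}\ge0$ that vanish off the six edges just listed and whose sum over the edges is one. On each edge, the shuttle goes back and forth until the time $\alpha_{jk}\tau^{20}$ has elapsed. A bounded number of additional trips along $\{1,5\}$ and $\{5,6\}$ connect these stages, and leave the family aimed at $z_5$ again. The round has length $h=\tau^{20}+O(\ell)$, and the time spent on $\{j,k\}$ is $\alpha_{jk}h+O(\ell)$.

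\begin{lemma}\label{l:round}
Suppose that \eqref{H3} holds at the start of a round, and that \eqref{H1} and \eqref{H2} hold with their right sides halved. Then the round can be carried out. During the round, the main vortices and the errors $e_i$ change by $O(\tau^{18})$. For $j\le6$,
\begin{equation}\label{avg}
\frac{z_j(t+h)-z_j(t)}h=\sum_{k\le6,\ k\ne j}\frac{i\,(\gamma_k+\alpha_{jk}/\gamma_j)}{\ov{z_j(t)-z_k(t)}}+\frac1h\int_t^{t+h}\cU(z_j)+O(\tau^{10}).
\end{equation}
\end{lemma}

\begin{proof}
Consider a trip from $z_k$ to $z_l$ of duration $\Delta t$. Its final value of $n$ appears in \eqref{kick} twice: for $z_k$ in this trip, and for $z_l$ in the next one. By \eqref{nformula}, the two contributions are
\[
\frac{i\,\Delta t}{\gamma_k\,\ov{(z_k-z_l)}}+O(\ell^{4/3})\qquad\text{and}\qquad\frac{i\,\Delta t}{\gamma_l\,\ov{(z_l-z_k)}}+O(\ell^{4/3}).
\]
We sum over the trips of the round completed so far. There are $O(h/(\ell\tau))$ of them, and the unmatched terms at the two ends are $O(\ell)$. So the total error is $O(h\ell^{1/3}/\tau+\ell)=O(h\tau^{10})$.

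Since $|v_j|\lesssim\tau^{-2}$, the main vortices have moved by $O(h\tau^{-2})=O(\tau^{18})$. By \eqref{apriori}, the same bound holds for the changes of the $e_i$. Thus \eqref{H1} and \eqref{H2} persist and the edges remain clear. Lemma \ref{l:size} restores \eqref{H3} after each trip. So Proposition \ref{p:step} applies until the round ends.

Finally, freezing the positions at time $t$ in the kernels $1/\ov{(z_j-z_k)}$ costs $O(\tau^{-4}\tau^{18})$. This proves \eqref{avg}.
\end{proof}

\subsection{The choice of the itinerary}

\begin{proposition}\label{p:itinerary}
For some $\nu\in J_5$, the solution with data \eqref{flat} and \eqref{data} exists and is admissible on $[t_0,0)$. It satisfies \eqref{H1}, \eqref{H2} and $|n|\approx\ell$ at all times. Moreover, there is $x_*\in\R$ with
\begin{equation}\label{drift}
|\Re z_1(t)-x_*|\lesssim d^{\frac{11}{10}} .
\end{equation}
\end{proposition}

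\begin{proof}
We show by induction that the hypotheses of Lemma \ref{l:round} hold at the start of every round. To choose the $\alpha_{jk}$, we fix one parameter $\nu_0$ in the current interval. We let $\omega_i=e_i/|e_i|$ for that solution, with $\omega_i=1$ if $e_i=0$. Below, $\Delta$ denotes the increment over the round.

\emph{The size of the pair.} The interaction between $z_1$ and $z_2$ contributes the same amount to both of them in \eqref{avg}. The other main vortices and $\cU$ contribute $O(\tau d^{-6/5})=o(1)$ to the difference. Hence
\[
\frac{\Delta e_1}h=1+\frac{8i\alpha_{15}}{\ov{z_1-z_5}}+\frac{8i\alpha_{16}}{\ov{z_1-z_6}}+o(1).
\]
Since $|z_1|\le\frac1{100}+o(1)$, the coefficients of $\alpha_{15}$ and $\alpha_{16}$ are within $\frac1{20}$ of $4(-1+i)$ and $4(-1-i)$. We choose
\[
\alpha_{15}=\frac18+\frac{\Re\omega_1-\Im\omega_1}{16},\qquad\alpha_{16}=\frac18+\frac{\Re\omega_1+\Im\omega_1}{16}.
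\]
Both numbers lie in $(0,\frac14)$, and
\begin{equation}\label{f1}
\Big|\frac{\Delta e_1}h+\frac{\omega_1}2\Big|\le\frac1{10}.
\end{equation}

\emph{The depth of the pair.} By \eqref{avg}, \eqref{H1} and \eqref{field},
\begin{equation}\label{z1}
\frac{\Delta z_1}h=\frac{i\,(8\alpha_{12}-\frac18)}\tau+O(d^{-\frac7{10}}).
\end{equation}
We take $\alpha_{12}=\frac1{32}$ if $\omega_2=1$, and $\alpha_{12}=0$ if $\omega_2=-1$. The main term is then $i\omega_2/(8\tau)$. The surface moves with speed $O(d^{-7/10})=o(1/\tau)$, and $|\dot d_*|\le(\frac1{50}+o(1))/\tau$. Therefore
\begin{equation}\label{f2}
\omega_2\,\Delta e_2\le-\frac h{10\tau}.
\end{equation}

\emph{The size of the binary.} We choose $k_*$ for the parameter $\nu_0$. We give the fraction $\frac14$ to one of the edges $\{3,k_*\}$ and $\{4,k_*\}$, and zero to the other. With $Q=z_3-z_4$, \eqref{avg} gives
\[
\frac{\Delta Q}h=\frac{16i}{\bar Q}\pm\frac i{32\,\ov{(z_3-z_{k_*})}}+o(1),
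\]
where the sign depends on the chosen edge. The first term is perpendicular to $Q$. By the choice of $k_*$, the component of the second term along $Q$ is at least $\frac1{100}$ in absolute value. Also $|\Delta Q|^2/|Q|\lesssim h\tau^{14}$, and $\Delta(\tau^2)=o(h)$. So we can choose the edge so that
\begin{equation}\label{f3}
\omega_3\,\Delta e_3\le-\frac h{200}.
\end{equation}

The fractions chosen so far have sum less than one, and we give the rest to $\{5,6\}$. By \eqref{diam}, the inequalities \eqref{f1}, \eqref{f2} and \eqref{f3} hold for every parameter that survives the round.

We now check that $|e_i|\le\tau^5$ at the end of the round, for each such parameter. If $|e_i|\le\tau^5/2$ at the start, this follows from $\Delta e_i=O(\tau^{18})$. Otherwise \eqref{diam} gives $e_i/|e_i|=\omega_i+o(1)$. Then $|e_i|$ decreases by at least $h/200$, whereas $\tau^5$ decreases by at most $5\tau^4h$.

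Next, consider $\Re z_1$, $\frac12(z_3+z_4)$, $z_5$ and $z_6$. By \eqref{avg} and \eqref{z1}, they change by $O(hd^{-7/10})$ in each round. By \eqref{ints}, their total change is $O(d_0^{11/10})=o(d_0)$. This closes the induction. Summing the same bound over the rounds after time $t$ gives \eqref{drift}.

The rounds have length comparable to $\tau^{20}$, so they exhaust $[t_0,0)$. The parameter intervals are nested and compact. We take $\nu$ in their intersection.
\end{proof}

\subsection{The proof of the main theorem}

Consider the solution of Proposition \ref{p:itinerary}. By \eqref{apriori}, its surface is an analytic graph with slope $o(1)$. The functions $\theta,U,V$ are continuous in every $H^k$ for $t<0$. The same is true of $\Im z$, since $\Im z_t=c\sin\theta+V\cos\theta$, and hence of $\eta$.

\emph{The collision.} By \eqref{embed} and \eqref{apriori}, we have $\|\theta_s\|_{L^\infty}=o(d^{-1/2})$ and $\|\theta_{ss}\|_{L^\infty}=o(d^{-3/2})$. Together with \eqref{N1} and $c_s=V\theta_s$, this gives
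\begin{equation}\label{transport}
\|c\theta_s\|_{L^\infty}=o(d^{-\frac65}),\qquad\|(c\theta_s)_s\|_{L^\infty}=o(d^{-\frac{11}5}).
\end{equation}
Since $\|V\|_0\lesssim d^{-1/5}$, it follows that
\begin{equation}\label{thetat}
\|\theta_t\|_{L^\infty}\lesssim d^{-\frac65},\qquad\|\theta_{st}\|_{L^\infty}\lesssim d^{-\frac{11}5}=\tau^{-\frac{11}9}.
\end{equation}
So $z$ and $\theta$ converge uniformly as $t\to0$, to limits $z^*$ and $\theta^*$, and $\|z-z^*\|_{L^\infty}\lesssim d^{11/10}$. Define $s_*$ by $\Re z^*(s_*)=x_*$. For $\tau\le\tau_0/2$, we have $D(z_1)=d+O(\tau^5)$ and $|z_1-z_2|\le 2\tau=o(d)$. Hence $z_1$ and $z_2$ converge to $z_*=z^*(s_*)$, and their distance to $\Gamma_t$ is comparable to $\tau^{5/9}$.

\emph{The blow-up rates.} Let
\[
f^0(t,s)=\frac\tau4\,\Re\frac1{(s-s_*+id)^2}.
\]
We claim that
\begin{equation}\label{Vasym}
\|V-f^0\|_0=o(d^{-1/5})\qquad\text{for }\tau\le\tau_0/2 .
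\end{equation}
By Lemma \ref{l:K}, $\|V-f\|_0\lesssim Ad^{-1/5}$, and $A=o(1)$. In $f$, the vortices $z_3,\dots,z_6$ contribute $O(1)$, and the shuttle contributes $O(\ell d^{-2})$. For the pair we use \eqref{dipole} and \eqref{factor}. If $x\in[z_2,z_1]$, then $D(x)=d+o(d)$, and $s_x=s_*+o(d)$ by \eqref{drift}. Hence
\[
\big\|z_s(z-x)^{-2}-(s-s_*+id)^{-2}\big\|_0=o(d^{-2}).
\]
Since $2\gamma_1(z_1-z_2)=\frac\tau4+O(\tau^5)$, the claim follows.

In particular $V(t,s_*)=-(\frac14+o(1))\tau^{-1/9}$. Together with \eqref{N1}, this gives $\|V\|_{L^\infty}\approx\tau^{-1/9}$. By \eqref{Vasym}, \eqref{embed} and \eqref{transport}, for $\tau\le\tau_0/2$ we have
\begin{equation}\label{thetaasym}
\theta_t=f^0_s+R,\qquad\|R\|_{L^\infty}=o(d^{-\frac65}),\qquad\|R_s\|_{L^\infty}=o(d^{-\frac{11}5}).
\end{equation}
Moreover $f^0_{ss}(t,s_*)=\frac32\tau^{-11/9}$. We integrate in time, using \eqref{thetat} for $\tau\ge\tau_0/2$, and obtain
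\[
\theta_s(t,s_*)=\Big(\frac{27}4+o(1)\Big)\tau^{-\frac29}+O\big(\tau_0^{-\frac29}\big).
\]
Also $\|\theta_s\|_{L^\infty}\lesssim\tau^{-2/9}$, by \eqref{thetat}. Since $\eta_{xx}=\theta_s/\cos^3\theta$, this is the asserted rate for the curvature.

\emph{The limiting surface.} By \eqref{thetat}, for $y>0$,
\[
|\theta^*(s+y)-\theta^*(s)|\lesssim\int_0^\infty\min\big(d^{-\frac65},\,y\,d^{-\frac{11}5}\big)\,d\tau\lesssim y^{\frac35}.
\]
So the limiting graph is of class $C^{1,3/5}$. Since $f^0_s(t,s_*)=0$, \eqref{thetaasym} gives in the same way
\[
\theta^*(s_*+y)-\theta^*(s_*)=-\int_0^\infty\frac\tau2\,\Re\frac1{(y+id)^3}\,d\tau+o(1)\,y^{\frac35}+O\big(y\,\tau_0^{-\frac29}\big).
\]
After the substitution $d=yx$, the main term equals
\[
\frac9{10}\,y^{\frac35}\int_0^\infty\frac{x^{13/5}(3x^2-1)}{(1+x^2)^3}\,dx=\frac{117}{10}\,\mathrm B\Big(\frac95,\frac65\Big)\,y^{\frac35},
\]
where $\mathrm B$ is Euler's Beta function. The constant is positive. So for small fixed $\tau_0$, the function $\theta^*$ is not H\"older continuous at $s_*$ with any exponent above $\frac35$.

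\emph{Rescaling.} Multiply lengths by $L$ and times by $S$. This maps solutions to solutions, and replaces $(\gamma_j,g,\sigma)$ by
\[
\big(L^2\gamma_j/S,\ Lg/S^2,\ L^3\sigma/S^2\big).
\]
Given $g,\sigma,\mu$ as in Theorem \ref{t:main}, take $L=100$ and $S=\pi L^2/(4\mu)$. Carry out the construction with gravity $S^2g/L$ and surface tension $S^2\sigma/L^3$. Then rescale, and move the initial time to zero.

The circulations become $8\mu\gamma_j$, as required, and the vortices start at depth at least one. Before rescaling, the initial normal velocity is $2\Re\sum_j\gamma_j/(s-z_j)$, with $\Im z_j\le-\frac1{100}$. Its $H^k$ norm is bounded by a constant that depends only on $k$. Velocities are multiplied by $L/S$, which is a fixed multiple of $\mu$. This proves (1). Finally $T=S\tau_0$, so both $T$ and the slope are less than $\epsilon$ when $\tau_0$ is small. The proof of Theorem \ref{t:main} is complete. \qed

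\end{document}
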